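\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\title[Domains of quadratic growth]{The birational classification of noncommutative domains of quadratic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\scl}{sc}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\supp}{supp}
\def\Ascr{\mathcal A}\def\Dscr{\mathcal D}\def\Escr{\mathcal E}
\def\Fscr{\mathcal F}\def\Gscr{\mathcal G}\def\Kscr{\mathcal K}
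\def\Lscr{\mathcal L}\def\Mscr{\mathcal M}\def\Nscr{\mathcal N}
\def\Oscr{\mathcal O}\def\Rscr{\mathcal R}\def\Xscr{\mathcal X}
\def\ZZ{\mathbb Z}\def\PP{\mathbb P}\def\LL{\mathbb L}\def\FF{\mathbb F}
\def\oo{\mathfrak o}\def\pp{\mathfrak p}\def\eps{\varepsilon}

\begin{document}
\begin{abstract}
Let $A$ be a finitely generated domain of quadratic growth over an algebraically closed field of characteristic zero. We show that its division algebra of fractions is finite over its centre, or comes from an Ore extension of the function field of a curve, or is the function field of a Sklyanin algebra. This is Artin's conjectured birational classification, for non-commutative affine surfaces. No noetherian or homological hypothesis is made.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We work over an algebraically closed field $k$. An algebra generated by a finite dimensional subspace $V\ni 1$ is said to have \emph{quadratic growth} if $\dim V^n=O(n^2)$. A domain $A$ with this property is the coordinate ring of a non-commutative affine surface (or curve) in the widest sense. It is an Ore domain, and we call $\Frac(A)$ its \emph{function field}.

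Examples are easy to find: the Weyl algebra, the quantum plane, differential operators on a curve, or the complement of the elliptic curve in a Sklyanin plane \cite{ATV}. Their function fields are much less varied. Presotto and Van den Bergh \cite{PV} showed that Sklyanin quadrics have the same function fields as Sklyanin planes, and many further birational equivalences were established in \cite{Rains,RSS}. Such results are predicted by a conjecture of Artin \cite{Artin}, according to which all function fields of non-commutative surfaces belong to one short list. They concern surfaces given by an explicit construction. In this paper we derive the list from the growth condition alone.

\begin{theorem}\label{main}
Assume that $k$ has characteristic zero, and let $A$ be a finitely generated domain of quadratic growth over $k$. Then $D=\Frac(A)$ is isomorphic to one of the following.
\begin{enumerate}
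\item A division algebra which is finite over its centre.
\item $K(t;\sigma)$ or $K(t;\delta)$, where $K$ is the function field of a curve, $\sigma$ is an automorphism and $\delta$ is a derivation.
\item The ring of invariants $K(t;\sigma)^\iota$, where $K$ is the function field of an elliptic curve, $\sigma$ is a translation of infinite order, and $\iota$ acts by $-1$ on the curve and by $t\mapsto t^{-1}$.
\end{enumerate}
\end{theorem}
The algebras in (3) are the function fields of the Sklyanin algebras which are not finite over their centres (see \cite{Artin,VdB}). Thus this is Artin's list.

As in the commutative case, the task is to find a ruling, and like Mori we find it in positive characteristic. A priori $A$ need not be finitely presented or have a reasonable reduction modulo any prime. So we first construct a ``curve at infinity'' (\S\ref{secmodule}, \S\ref{secdivisor}). It is used in \S\ref{secred} to reduce $A$, with negligible loss of growth, to orders of large degree on commutative surfaces. In \S\ref{seccentre} we compare their growth with the Riemann--Roch formula. It turns out that in the limit the ramification divisor is anticanonical, so that the centres are ruled. The fibres give $A$-modules of linear growth in characteristic zero (\S\ref{secfibre}), and these determine $D$ (\S\ref{secfields}).

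\begin{remark}
Non-commutative curves were classified by Artin and Stafford \cite{AS}. For surfaces, the birationally commutative case is treated in \cite{RS,Sierra} and the birational geometry of case (1) in \cite{CI}; we use the canonical divisor of an order in the spirit of the latter. Reduction modulo $p$ is applied to Weyl algebras in \cite{BK} and to embeddings between algebras of type (2) in \cite{BIR}. Bell \cite{Bell} proved that filtered deformations of commutative algebras of dimension two are PI in positive characteristic, which should be compared with Lemma \ref{finitefield}. The idea of studying $D$ through its valuations is Artin's \cite{Artin}. Our counts of leading terms are modelled on Okounkov bodies \cite{LM}.
\end{remark}

\begin{remark}
Artin stated his conjecture for three-dimensional graded domains $R$ subject to homological conditions. If $R$ is generated in degree one, $\dim R_n=O(n^2)$, and $R$ has a homogeneous normal element $g$ of positive degree, then Theorem \ref{main} applies to $R[g^{-1}]_0$ without such conditions. We do not treat graded domains without a normal element, nor domains of Gelfand--Kirillov dimension two whose growth is faster than quadratic.
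\end{remark}

\section{Reminder on growth}
From now on $A$ is a domain of quadratic growth which is not PI, and $A_n=V^n$. Modules are right modules. For a field $F\supset k$ the algebra $A_F=A\otimes F$ is a domain, and we put $D_F=\Frac(A_F)$. The characteristic is arbitrary until \S\ref{secred}.

We use the following facts \cite{KL,MR}. By the theorems of Bergman and Small--Stafford--Warfield, $\dim A_n\ge n^2/2$, and proper quotients of $A$ have at most linear growth. A prime algebra of polynomial growth inside an artinian ring is Goldie \cite{IS}. An order in a matrix ring over a division ring contains the matrices over a (non-unital) order in that division ring (Faith--Utumi).

Put $\nabla_L(n)=\dim A_n-\dim A_{n-L}$. Its average over $J\le n\le 2J$ is $O(LJ)$. Hence
\begin{equation}\label{curve}
\text{for $0\ne a\in A_m\otimes F$, $n\ge m$, the span of $A_n$ in $A_F/aA_F$ has dimension $O(mn)$.}
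\end{equation}
We call $n$ \emph{good} if $\nabla_L(n)\le cn$ for the values of $L$ in use, $c$ being a large constant. If $y\in D$ and $yb\in A_L$ with $0\neq b\in A_L$, then $ybA_{n-L}\subset A_n$. So
\begin{equation}\label{folner}
\{w\in A_n\mid yw\in A_n\}\text{ has codimension at most }\nabla_L(n)\text{ in }A_n,
\end{equation}
and similarly on the other side.

A subspace $Y$ of an $A_F$-module is \emph{almost invariant} if $\dim YV/Y<\infty$. This is preserved by finite sums, finite intersections and images. For a subspace $\Gamma\subset X\oplus X'$ and $Y\subset X$ put $\Gamma(Y)=\{x'\mid (y,x')\in\Gamma\text{ for some }y\in Y\}$.

\begin{lemma}\label{filtered}
Let $X,X'$ be $A_F$-modules with exhaustive filtrations such that $X_{n+1}=X_nV$, $X'_{n+1}=X'_nV$ for $n\gg0$ and $\dim X'_n/X'_0<\infty$. Let $\Gamma\subset X\oplus X'$ be almost invariant and contain $X'_0$. If $\Gamma(X)$ has finite codimension, then there is $c$ with $\Gamma(X)\cap X'_n\subset\Gamma(X_{n+c})$ for all $n\ge0$.
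\end{lemma}
\begin{proof}
Adding a complement of $\Gamma(X)$ to $\Gamma$, we may assume $\Gamma(X)=X'$. Choose a large $c_0$ with $\Gamma V\subset\Gamma+X_{c_0}\oplus X'_{c_0}$, and $c\ge c_0$ with $X'_{c_0}\subset\Gamma(X_c)$. Then $\Gamma(X_{n+c})V\subset\Gamma(X_{n+c+1})$, and we use induction.
\end{proof}

\begin{lemma}\label{length}
For $0\neq a\in A_F$ the $D\otimes F$-module $(D\otimes F)/a(D\otimes F)$ has finite length.
\end{lemma}
\begin{proof}
A strictly increasing chain cuts out a chain in the image of $A_F$ whose factors are non-zero and torsion free over $A$. A non-zero cyclic submodule of such a factor is faithful over $A$, so it is infinite dimensional over $F$. Thus each factor contributes at least $n-O(1)$ to \eqref{curve}.
\end{proof}

The next result is an infinite dimensional version of Hopf's lemma on bilinear maps.
\begin{lemma}\label{hopf}
Let $\Omega$ be an uncountable algebraically closed field, and let $T,T'$ be countably infinite products of copies of $\Omega$. Let $E\ne0$ be a finite dimensional space of continuous maps $T\to T'$ whose non-zero elements are injective. Then some non-zero element of $E$ has a cokernel of dimension $\ge\dim E-1$.
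\end{lemma}
\begin{proof}
Dually we have surjections $U'\to U$ between spaces of countable dimension. The locus $Z_i\subset\PP(E)$ where the kernel has dimension $\ge i$ is a countable union of closed sets. It suffices to show that every irreducible closed $W\subset Z_i$ of positive dimension has a subvariety of codimension $\le1$ inside $Z_{i+1}$. If not, a very general curve in $W$ avoids $Z_{i+1}$. On its normalization consider $U'\otimes\Oscr(-1)\to U\otimes\Oscr$. The kernel $\Kscr$ is a vector bundle of rank $i$. The cokernel has zero fibres, and it is torsion free because the kernels on the fibres do not jump. Being countably generated, it vanishes. So $U$ embeds in $H^1(\Kscr)$, which is absurd.
\end{proof}

\section{Construction of a module over a skew Laurent series field}\label{secmodule}
Until the end of the proof we assume that $k$ is countable. Fix an uncountable algebraically closed field $\Omega\supset k$. In this section subspaces and spans are taken over $\Omega$.

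\begin{proposition}\label{laurent}
There are $\vartheta\in\Aut(\Omega/k)$, a finite dimensional left vector space $T$ over $\LL=\Omega((s;\vartheta))$ with an irreducible $\LL$-linear action of $A$, and a lattice $T_0\subset T$ such that $T_0V\subset s^{-1}T_0$, $T=T_0A$, and
\begin{equation}\label{izumi}
\dim s^{-m}T_0/T_0a=O(m)\quad\text{uniformly for }0\neq a\in A_m\otimes\Omega.
\end{equation}
\end{proposition}

A \emph{cut} is a pair $(X,Y)$ where $X$ is an $A_\Omega$-module and $Y$ is an almost invariant subspace of infinite codimension which generates $X$. Put $X_n=YV^n$ and $f(n)=\dim X_n/Y$. Then $f(n)\ge n$. The cut is \emph{admissible} if $f(n)=O(n)$ and the kernel of $a:X/Y\to X/X_m$ has dimension $O(m)$, uniformly for $0\ne a\in A_m\otimes\Omega$. Fix a Banach limit $\Lim$ and put $\rho(Y)=\Lim f(n)/n$.

\begin{lemma}
Admissible cuts exist.
\end{lemma}
\begin{proof}
Take $x\in A\setminus k$ and $\lambda\in\Omega\setminus k$. The module $A_\Omega/(x-\lambda)A_\Omega=\Omega\otimes_{k[x]}A$ is infinite dimensional, since $A$ does not embed in a matrix ring over $k(x)$. By Zorn's lemma it has an infinite dimensional quotient $M$ whose non-zero submodules have finite codimension. Filter $M$ by the spans $M_n$ of the $A_n$. Proper quotients of $A$ have finite rank over $k[x]$, so $A$ acts faithfully on $M$.

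We claim that a homomorphism $\varphi:M'\to M$ from a non-zero submodule is a scalar. Otherwise $\varphi$ has no eigenvector, and so $M$ embeds in the cokernel of $y-\varphi:\Omega(y)\otimes M'\to\Omega(y)\otimes M$. By Lemma \ref{filtered}, $\varphi(M'\cap M_n)\subset M_{n+c}$. The span of $M_{n+c}$ in the cokernel thus has dimension at most $\dim M_{n+c}-\dim(M'\cap M_n)$, which is bounded for infinitely many $n$. Then $A$ embeds in a matrix ring over $\Omega(y)$, a contradiction.

It follows as in the density theorem that if $\xi_1,\dots,\xi_J\in M$ are linearly independent, then $(\xi_1,\dots,\xi_J)$ generates a submodule of finite codimension in $M^J$. If all $\xi_j$ are killed by $0\ne a\in A_m\otimes\Omega$, then $J=O(m)$ by \eqref{curve} and Lemma \ref{filtered}. So $(M,M_0)$ is admissible.
\end{proof}

\begin{lemma}\label{quotient}
Let $(X,Y)$ be admissible and let $Y'\supset Y$ be almost invariant of infinite codimension. Then $(X,Y')$ is admissible and $\rho(Y')=\rho(Y)-\size Y'$, where $\size Y'=\Lim\frac1n\dim (Y'\cap X_n)/Y$.
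\end{lemma}
\begin{proof}
We have $Y'+X_n\subset Y'V^n\subset Y'+X_{n+c}$, which gives the statements on growth. Let $Z=\{x\mid xa\in Y'V^m\}$. As $(Z\cap X_n)a\subset Y'V^m\cap X_{n+m}$, admissibility of $Y$ yields
\[
\dim (Z\cap X_n)/(Y'\cap X_n)\le O(m)+\dim Y'V^m/Y'+\dim X_{n+m}/X_n.
\]
For infinitely many $n$ the right side is $O(m)$.
\end{proof}

Let $\rho_0$ be the infimum of $\rho$ over all admissible cuts. For a cut with $\rho(Y)\le\rho_0+\frac12$, call a subspace $Y'\supset Y$ \emph{small} if it is almost invariant of infinite codimension. By Lemma \ref{quotient}
\begin{equation}\label{gap}
\size Y'\le\tfrac12\quad\text{if $Y'$ is small.}
\end{equation}

\begin{lemma}\label{recurrent}
There is an $A_\Omega$-module $T$ with a filtration $(T_i)_{i\in\ZZ}$ such that $T_{i+1}=T_iV$ and $(T,T_0)$ is admissible with $\rho(T_0)\le\rho_0+\frac12$, and there is $0\ne a\in A_\Omega$, with the following property. For infinitely many $n>0$ there are $\xi_n\in T_{-n}$ and $g_n\in\Aut(\Omega/k)$ such that $\xi_nA+T_0$ has finite codimension and $B_n=\xi_ng_n(a)A+T_0$ is small.
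\end{lemma}
\begin{proof}
We use a variant of Furstenberg's correspondence principle. Put $\beta=\rho_0+\frac12$ and choose an admissible cut with $f(N)\le(\beta-\frac14)N$ for infinitely many $N$. The $n\le N$ with $f(n+L)-f(n)>\beta L$ for some $L\le N-n$ are covered by disjoint intervals on which $f$ has slope $>\beta$. So there are at most $f(N)/\beta$ of them.

Choose a basis of $X/Y$ adapted to the filtration. Then $V$ acts by blocks $G_i\to G_j$, $j\le i+1$, where $G_i=X_i/X_{i-1}$. Record the numbers $\dim G_i\in\{0,1,\dots,\infty\}$ and the type over $k$ of the family of all matrix entries, that is, the prime ideal of their relations. Such data, indexed by $\ZZ$, form a compact metrizable space for the constructible topology. Average over the first $N$ shifts of our datum (extended by zero) and pass to a limit. We get a shift invariant probability measure for which all $G_i$ are almost surely finite dimensional. Such a point can be realized over $\Omega$, uniquely up to $\Aut(\Omega/k)$. It defines a module $T=\bigcup T_i$, with $T_i=\prod_{j\le i}G_j$.

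The relations of $A$, the surjectivity of $G_i\otimes V\to G_{i+1}$ and bounds on kernels are first order conditions on finitely many blocks. So almost surely $T$ is an $A_\Omega$-module, $T_{i+1}=T_iV\ne T_i$, and the kernel of $a:T/T_i\to T/T_{i+m}$ has dimension at most $O(m)+\dim T_{i+m}/T_i$ for all $i$. Among these points, those with $\dim T_L/T_0\le\beta L$ for all $L\geq 0$ form a set $\Gscr$ of positive measure. On $\Gscr$ the cut $(T,T_0)$ is admissible with $\rho(T_0)\le\beta$. Counting dimensions in $T_0/T_i\to T_m/T_{i+m}$ gives $\dim T_m/T_0a=O(m)$.

Fix a point of $\Gscr$. Let $B$ be a closed submodule which is maximal subject to $T_{i+1}\not\subset B+T_i$ for all $i$. Apply Lemma \ref{hopf} to the images of $T_0$, $T_m$ in $T/B$ and to $E=A_m\otimes\Omega$, for large $m$. We find $a\ne0$ and $\xi\notin B$ with $\xi a\in B$. By maximality $\xi A+B+T_0$ has finite codimension. By Lemma \ref{filtered}, $\size(\xi A+T_0)\ge1$, so $\xi A+T_0$ has finite codimension by \eqref{gap}. Thus for some $\ell,L,j$ with $L\ge \max(\ell,0)$
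\[
\xi\in T_\ell,\qquad T_{L+1}\subset\xi A_j+T_L,\qquad T_{i+1}\not\subset\xi aA+T_i\ \text{ for all }i.
\]
There are countably many choices for $\ell,L,j$ and the type of $a$ over $k$. For each choice the points admitting such $(a,\xi)$ form a closed subset of $\Gscr$, by the compactness theorem. One of these subsets has positive measure. Poincar\'e recurrence gives a point whose backward shifts return to it infinitely often, and this is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{laurent}]
Let $\varphi_n:A_\Omega/aA_\Omega\to T/B_n$ be the semilinear map $u\mapsto\xi_ng_n(u)$. Call a finite set $J$ of indices independent if the image of $(\varphi_j)_{j\in J}$ has finite codimension. Singletons are independent, and $|J|$ is bounded by \eqref{curve} and Lemma \ref{filtered}. Take $J$ maximal and $n$ very large. For $i\in J$ let $\Gamma\subset T\oplus T$ consist of the pairs representing $(\varphi_i(u),\varphi_n(u))$ for some $u$ with $\varphi_j(u)=0$ for all $j\in J\setminus\{i\}$. It is an almost invariant subspace when the scalars on the two summands are twisted by $g_i$ and $g_n$.

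By maximality of $J$ the space $\Gamma(T_0)$ is small. Since $\varphi_n$ has infinite rank we may choose $i$ so that $\Gamma^{-1}(T_0)$ is small as well. Now enlarge $\Gamma$ by $T_c\oplus T_c$, for large $c$. These properties persist, and we have
\begin{equation}\label{contract}
\Gamma V\subset\Gamma+T_{c+1}\oplus T_{c+1},\qquad T_L\subset\Gamma^{-1}(T_{L-1})\quad\text{for all }L.
\end{equation}
The second inclusion holds because the constant of Lemma \ref{filtered} for $(\varphi_j)_{j\in J}$ does not depend on $n$, while $\xi_n\in T_{-n}$. As $\Gamma^{-1}(T_0)$ is small it implies $\size\Gamma(T)\ge1$. So by \eqref{gap} we may assume $\Gamma(T)=T$, increasing $c$.

If $Y$ is small then so is $\Gamma(Y)$. Otherwise, by Lemma \ref{filtered}, $\Gamma(Y\cap T_{L+c'})/\Gamma(T_0)$ would have dimension $\ge L-O(1)$, contradicting \eqref{gap}. Hence $Y_0=T_c$, $Y_{j+1}=\Gamma(Y_j)$ is an increasing sequence of small subspaces. From \eqref{contract} we get inductively $Y_jV\subset Y_j+T_{c+1}$. So $T_{L+1}\not\subset Y_j+T_L$ for all $L>c$ and all $j$, and $Y=\bigcup Y_j$ is small.

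On $U=T/Y$ the relation $\Gamma$ induces a surjective semilinear map $s$ with $sU_L\subset U_{L-1}$. By Lemma \ref{filtered}, $sU_{L+c'}\supset U_L$. As $U$ has linear growth, $\ker s$ is finite dimensional. Hence the inverse limit $\tilde T$ of $(U,s)$ is a non-zero finite dimensional vector space over $\LL$, with $\vartheta=g_ng_i^{-1}$, and $U=\tilde T/\tilde T_0$ for a lattice $\tilde T_0$. For $v\in V$ the map $x\mapsto s(xv)$ is well defined on $U$ and commutes with $s$, by \eqref{contract}. Composing $m$ such maps gives $x\mapsto s^m(xv_1\cdots v_m)$. So if we lift them to $\tilde T$ and divide by $s$, we obtain an $\LL$-linear action of $A$.

Since $T_{L+1}=T_LV$, some lattice $s^{-j}\tilde T_0$ generates $\tilde T$. By Lemma \ref{quotient} the kernel of $s^ma$ on $U$ has dimension $O(m)$. The same then holds for its cokernel on each $s^{-j}\tilde T_0/\tilde T_0$, which gives \eqref{izumi}. All this passes to an irreducible quotient of $\tilde T$.
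\end{proof}

\section{Construction of a curve at infinity}\label{secdivisor}
We write $\deg$ for the negative of a valuation, and for the logarithm of an operator norm.

\begin{lemma}\label{jsr}
Let $\Xscr\ni1$ be a finite set of endomorphisms of an $n$-dimensional vector space over a complete division ring with value group $\ZZ$. Put $h=\lim\frac1j\deg\Xscr^j$. Then $h\in\frac1i\ZZ$ for some $i\le n$, and $\deg\Xscr\le h$ for a suitable norm. If $h>0$ then some product of elements of $\Xscr$ has unbounded powers.
\end{lemma}
\begin{proof}
We have $h=\inf\deg\Xscr$, the infimum being over all norms, and every norm has an orthogonal basis. Among the norms with a given orthogonal basis the infimum is attained. It is the largest mean degree of a cycle of matrix entries, a fraction with denominator $\le n$. This proves the first two claims. If $h>0$ then, for an optimal norm, the leading terms of degree $h$ generate a semigroup which is not nilpotent. By Levitzki's theorem it contains an element which is not nilpotent.
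\end{proof}

\begin{proposition}\label{divisor}
$D$ is dense in $M_r(R)$, where $R$ is a complete discretely valued division ring whose residue field $K$ is the function field of a curve over $k$. The algebra $A$ is unbounded in $M_r(R)$.
\end{proposition}
\begin{proof}
Take $T$ from Proposition \ref{laurent}. By \eqref{izumi}, $D\subset\End_\LL(T)$. Let $\hat D$ be its closure. By Hensel's lemma for $\LL[X]$ each endomorphism $y$ gives a decomposition $T=T_<\oplus T_=\oplus T_>$, where $y^n\to0$ on $T_<$, $y^{-n}\to0$ on $T_>$, and $y$ is an isometry for some norm on $T_=$. By Lemma \ref{jsr} some $y_0\in A$ has $T_>\ne0$. We claim:
\begin{itemize}
\item[$(*)$] for every endomorphism $z\ne0$ there is a finite set $\Xscr\subset A$ such that $\max_{x\in\Xscr}|\xi xz|\ge2|\xi|$ for all $\xi\in T$.
\end{itemize}
Indeed, let $q$ be the projector on $T_>(y_0)$. By irreducibility there are finitely many $u_i,w_j\in A$ such that $\xi\mapsto(\xi u_iq)_i$ and $\xi\mapsto(\xi w_jz)_j$ are injective. Take $\Xscr=\{u_iy_0^nw_j\}$ with $n$ large.

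Let $e\in\hat D$ be a primitive idempotent and $R=e\hat De$. This ring contains the inverses of those of its elements which are invertible on $Te$. We show that for $y\in R$ only one of the three summands of $Te$ is non-zero. Take a counterexample with $\ell=\dim T_=$ minimal. For general $\lambda\in k$ put $y_1=y(\lambda+y)^{-1}$ and $y_2=y_1^2-y_1$. Then $y_2$ has the same $T_=$ as $y$, and $T_>(y_2)=0$. If $\ell=0$ then $y_1$ lifts to a non-trivial idempotent of $R$. So $\ell>0$. Apply $(*)$ to the projector on $T_=$. By Lemma \ref{jsr}, for every $n$ some product $y_3$ of the elements $exy_2^n$, $x\in\Xscr$, has $T_>\ne0$. For large $n$ these elements shrink the volume on every subspace of dimension $\ell+1$. So $T_=(y_3)\oplus T_>(y_3)$ has dimension $\le\ell$, against the minimality of $\ell$.

A non-invertible element of $R$ is therefore topologically nilpotent. By $(*)$ and Lemma \ref{jsr} it is zero. So $R$ is a division ring, in which an element has bounded powers if and only if its Dieudonn\'e determinant is integral. Hence the determinant defines a discrete valuation on $R$. As $\hat D$ is prime we get $\hat D=M_r(R)$, and $D$ is dense for the valuation. With $\pi$ a uniformizer and $K$ the residue division ring,
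\[
G:=\gr D=M_r(K[\pi^{\pm1};\sigma]).
\]
If $K=k$ then $D$ is PI. So take $z\in K\setminus k$, and let $u_1,\dots,u_q\in K$ be left independent over $k(z)$. We use \eqref{folner} for good $n$. Applied to $\pi$ it shows that the homogeneous pieces of $\gr A_n$ have dimension $\le cn$. The $w\in\gr A_n$ with all $u_iw\in\gr A_n$ form a subspace of codimension $O(n)$, which therefore occupies at least $n/3c$ degrees. In each of them $\gr A_n$ has rank $\ge q$ over $k(z)$. So $\gr A_n$ has codimension $\ge qn/3c$ in $\gr A_n+z\gr A_n$, and \eqref{folner} bounds $q$. Thus $K$ is finite over $k(z)$. It is PI, hence commutative by Tsen's theorem.

Finally, for a lift of $z$ the field $k(z)\subset R$ preserves a lattice in $Te$. Expanding in powers of $\pi$ we see that the valuation ring is bounded in norm. So the valuation and the norm define the same topology and the same bounded sets.
\end{proof}

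We write $|W|=\dim W$. For a subspace $W\subset D$ let its \emph{scalar part} $\scl W\subset K[\pi^{\pm1};\sigma]$ be spanned by the $f\pi^i$ with $M_r(k)f\pi^i\subset\gr W$. For a graded subspace $U$ of $K[\pi^{\pm1};\sigma]$ put $\partial U=\max(|U+Uz|,|U+U\pi|)-|U|$. Applying \eqref{folner} to lifts of the matrix units, of $z$ and of $\pi$ gives, for a fixed $L$,
\begin{equation}\label{scalar}
r^2|\scl A_n|\ge|A_n|-O(\nabla_L(n)),\qquad\partial\scl A_n=O(\nabla_L(n)).
\end{equation}

\begin{lemma}\label{ore}
For a finite set $Y\subset D\setminus\{0\}$ there is $b\in A$ with scalar leading term such that $b$ and all elements of $Yb$ lie in $A$ and have positive degree.
\end{lemma}
\begin{proof}
By \eqref{folner} and \eqref{scalar} there is such a $b$ if we ignore degrees. It remains to multiply by a power of an element with scalar leading term of positive degree. Take $0\ne f\in\scl A$ homogeneous and $w\in\gr A$ of very large degree with $w_{\beta\gamma}\ne0$. Then $\sum_\alpha(e_{\alpha\beta}f)w(e_{\gamma\alpha}f)$ is such a leading term.
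\end{proof}

\begin{lemma}\label{finitefield}
Over $\bar\FF_p$ every domain of quadratic growth is PI.
\end{lemma}
\begin{proof}
Otherwise the above applies, and $\sigma$ has finite order $m$. Put $\theta=\pi^{mp^j}$. Conjugation by $\pi^m$ is trivial on $G$, so $\theta a\theta^{-1}\to a$ as $j\to\infty$, for all $a\in A_\Omega$. If $a\neq0$ then $T_0a$ is open, so $T_0\theta a\subset T_0a\theta$ for large $j$. Thus
\[
\dim T_0/(T_0\theta+T_0\cap\ker a)=\dim T_0a/T_0\theta a\ge\dim T_0a/T_0a\theta=\dim T_0/T_0\theta .
\]
Hence $T_0\cap\ker a\subset T_0\theta$ for all large $j$, and $a$ is injective on $T_0$. Now Lemma \ref{hopf} contradicts \eqref{izumi}.
\end{proof}

To $U=\bigoplus U_i\pi^i$ we attach the set $S(U)=\{(i,y)\in\ZZ^2\mid0\le y<|U_i|\}$.
\begin{lemma}\label{bm}
We have $S(UU')\supset S(U)+S(U')$. If $|U|>2\partial U$ then for every finite non-empty $S\subset\ZZ^2$
\[
|S(U)+S|^{1/2}\ge(|U|-2\partial U)^{1/2}+|S|^{1/2}.
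\]
\end{lemma}
\begin{proof}
For non-zero subspaces of $K$ one has $|WW'|\ge|W|+|W'|-1$, by comparing orders at a point. This is the first claim. The set $S^\circ=\{x\mid x+\{0,1\}^2\subset S(U)\}$ has at least $|U|-2\partial U$ elements. Apply the Brunn--Minkowski inequality to $S^\circ+[0,1]^2$ and $S+[0,1]^2$.
\end{proof}
For good $m$ and all $n$ it follows that
\begin{equation}\label{persist}
r|\scl A_{nm}|^{1/2}\ge(n-1)(|A_m|-O(m))^{1/2}.
\end{equation}
In particular the limit $\omega=\lim2|A_n|/n^2$ exists.

\section{Reduction modulo $p$}\label{secred}
From now on $k$ has characteristic zero.

\begin{proposition}\label{reduction}
Let $Y\subset D$ be a sufficiently large finite set, containing a basis of $V$, and let $\oo_0\subset k$ be a finitely generated ring. There are a valuation ring $\oo\supset\oo_0$ of $k$ with residue field $\bar\FF_p$, a central simple algebra $Q$ over the function field $Z$ of a surface over $\bar\FF_p$, and an $\oo$-algebra map $\oo\langle Y\rangle\to Q$, such that:
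\begin{enumerate}
\item The image $\bar V$ of $V$ generates an order in $Q$, and $|\bar V^n|\le|V^n|$ for all $n$.
\item $Q$ has a filtration, lying over a prime divisor $C_v$ of $Z$, such that $\gr Q$ is the reduction $\bar G$ of $G$. The elements of $Y$ keep their leading terms.
\item Given $\eps>0$ we have $|\bar V^n|\ge(\omega-\eps)n^2/2$ for all $n\ge n_0(\eps)$, as soon as $Y$ and $\oo_0$ are large enough.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Dscr=\bigoplus_n\{x\in D\mid\deg x\le n\}t^n$, so that $\Dscr/t\Dscr=G$. By Lemma \ref{ore} there are homogeneous $s,s',a\in\Dscr\cap A[t]$ of positive degrees $E,E+1,E$, with non-zero scalar images in $G$, such that $z=s^{-1}a$ has non-constant image in $K$. Enlarging $\oo_0$, spread out the curve, $\sigma$, and the finite map $z$ to $\PP^1$. For $\oo_0\subset\oo\subset k$ let $\oo(z)$ be the localization of $\oo[z]$ at the polynomials whose coefficients generate the unit ideal. The curve defines a finite $\oo(z)$-algebra $K_\oo$, and we put $G_\oo=M_r(K_\oo[\pi^{\pm1};\sigma])$.

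Use Lemma \ref{ore} to write $Y$, $\pi^{\pm1}$, and lifts of the matrix units and of module generators of $K_{\oo_0}$ over a common denominator. Let $y_1,\dots,y_q\in\Dscr$ consist of $t,s,s',a$ and the homogenized numerators and denominator. Let $S_\oo\subset\Dscr$ be the smallest graded $\oo$-algebra containing the $y_i$ and the inverses of those of its homogeneous elements which become units in $G_\oo$. For $\oo_0$ large, $S_\oo$ maps onto $G_\oo$. Let $I_\oo$ be the kernel.

\emph{Step 1: the degree zero part of $\Gamma=S_k/(tS_k+I_k^j)$ has left dimension over $k(z)$ bounded independently of $j$.}
Let $B$ be the image of $k\langle y_1,\dots,y_q\rangle$ in $\Gamma$. Then $\sum_{i\le n}|B_i|=O(n^2)$ uniformly in $j$, and $B$ contains units of $\Gamma$ of degrees $E$ and $E+1$. By averaging we find a sequence of $n$ along which $|B_{n+i}|-|B_n|$ is bounded for each $i\in\ZZ$, and $|B_{n+E}|-|B_n|\le c$ with $c$ independent of $j$. Consider the homogeneous $\gamma\in\Gamma$ such that, for each $i$, the image of $\gamma B_{n+i}$ in $\Gamma/B$ has bounded dimension. They are closed under sums, products and inverses, so they span $\Gamma$.

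Let $\gamma_1,\dots,\gamma_l\in\Gamma_0$ be independent over $k(z)$. The $w\in B_n$ with all $\gamma_iw\in B_n$ form a subspace of bounded codimension. The image of $B_n$ in $G$ contains spaces of scalars of unbounded dimension, so some such $w$ is a unit. Hence $l$ is at most the rank of $B_n$ over $k(z)$. This is at most $|B_n+zB_n|-|B_n|=|sB_n+aB_n|-|B_n|\le c$.

\emph{Step 2: if $\oo_0$ is large, there is $j$ such that for every valuation ring $\oo\supset\oo_0$ the left $G_\oo$-module $I_\oo/I_\oo^2$ is finitely generated and $I_\oo^j\subset tS_\oo+I_\oo^{j+1}$.}
For $\oo=k$ this follows from Step 1. As $G_\oo$ is flat over $\oo$ there is an exact sequence
\[
0\to I_\oo/I_\oo^2\to G_\oo\otimes_{S_\oo}\Omega^1_{S_\oo}\otimes_{S_\oo}G_\oo\to G_\oo\otimes_\oo G_\oo\to G_\oo\to0,
\]
where $\Omega^1$ denotes non-commutative differentials. The second term is generated by the $dy_i$. So $I_\oo/I_\oo^2$ is a quotient of the kernel of $(G_\oo\otimes G_\oo)^q\to G_\oo\otimes G_\oo$. By flatness this kernel is obtained from the one for $\oo_0$ by base change and localization, and $G_{\oo_0}\otimes G_{\oo_0}^{\mathrm{op}}$ is noetherian. Thus one finite set generates the bimodule $I_\oo/I_\oo^2$ for all $\oo$.

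Move it to degree zero by units, and enlarge it to a set $h_1,\dots,h_l$ which spans $(I_k/I_k^2)_0$ over $k(z)$ on the left. Express $h_iz$, $\pi^{\pm1}h_i\pi^{\mp1}$, and the left and right products of the $h_i$ with module generators of $(G_{\oo_0})_0$, as left combinations of the $h_i$. These finitely many relations hold over $\oo_0$ after enlarging it. The matrix of right multiplication by $z$ has no constant eigenvalue, and we may assume the same for all its reductions. Then the left $\oo(z)$-span of the $h_i$ is stable under $\oo(z)$ on the right, and so equals $(I_\oo/I_\oo^2)_0$. The second assertion now amounts to one relation for each product of $j$ of the $h_i$, and these too hold over a large $\oo_0$.

\emph{Step 3.} Choose $\oo$ with residue field $\bar\FF_p$, and let $\hat S$ be the graded $I_\oo$-adic completion of $S_\oo\otimes\bar\FF_p$. By Step 2 it is $t$-adically complete and $(\hat S/t\hat S)_0$ is finite over $\bar\FF_p(z)$. In particular $\hat S$ is graded noetherian. The finitely generated $\oo(z)$-module $(S_\oo/I_\oo^L)_0$ has rank $\ge L$, as one sees in $\Dscr/t^L\Dscr$. So its reduction has dimension $\ge L$, and $t$ is not nilpotent in $\hat S$. Therefore $\hat Q=\hat S[t^{-1}]_0$ is a non-zero complete filtered ring, and $\gr\hat Q$ has a nilpotent ideal $J$ with quotient $\bar G$.

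Finitely generated torsion free $\oo$-modules are free. So the dimension of the span of finitely many elements cannot increase under reduction. If $Y$ contains lifts of a basis of $M_r(\scl A_m)$, then Lemma \ref{bm} shows that \eqref{persist} holds for the scalar parts of the $\bar V^{nm}$, taken in $\bar G$. This gives (3).

Suppose $J\ne0$. Take $y\in S_\oo[t^{-1}]_0$ whose leading term in $\gr\hat Q$ lies in $J$ and is killed by $J$ on the left. Then
\[
(r^2+1)|\scl\bar V^n|\le|\bar V^n+\bar V^n\bar y|\le|A_n+A_ny|\le|A_{n+L}|.
\]
For large $m$ this contradicts \eqref{persist}. So $\gr\hat Q=\bar G$, and $\hat Q$ is simple artinian.

The algebra $\bar A$ generated by $\bar V$ is prime because $\gr\bar A$ is. So it is Goldie. By Faith--Utumi, its quotient ring is a matrix ring over the function field of a finitely generated domain inside $\bar A$. By Lemma \ref{finitefield}, $\bar A$ is PI. Its central elements commute with the image of $S_\oo[t^{-1}]_0$, which is dense, so they are central in $\hat Q$. Hence the quotient ring $Q$ of $\bar A$ is a dense subring of $\hat Q$. Its centre has transcendence degree two by (1) and (3). The remaining claims follow.
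\end{proof}

\section{Reminder on discriminants}
Let $X$ be a smooth projective surface over an algebraically closed field of characteristic $p$, and let $\alpha$ be the class of a central simple algebra of degree $N$ over its function field. The period of $\alpha$ equals its index \cite{dJ,Lieblich}. Let $\Lambda$ be a maximal order.

For a curve $C$ let $e_C$ be the index of $\alpha$ over the completion at $C$. The residue ring of the local division algebra is a field by Tsen's theorem. It is a simple extension of $k(C)$, so its degree and the ramification index both equal $e_C$. Let $\delta_C$ be $N^{-2}$ times the order along $C$ of the discriminant of $\Lambda$. The divisor $\delta=\sum\delta_CC$ depends only on $\alpha$, and $2c_1(\Lambda)=-N^2\delta$. We say that $C$ is \emph{tame} if $\alpha$ splits over the strict henselization at $C$, and \emph{wild} otherwise. In the tame case $\delta_C=1-1/e_C$ and $e_C$ is the local period. In the wild case $p$ divides $e_C$ and $\delta_C\ge1-1/e_C$.

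\begin{lemma}\label{wild}
If $C$ is wild and $\delta_C<p/2$ then $\delta_C=g+1+O(g/p)$, for an integer $g\ge1$ depending only on the class of $\alpha$ over the strict henselization.
\end{lemma}
\begin{proof}
Let $L=\kappa((t))$ be the completed strict henselization. Kato \cite[2.1, 3.2]{Kato} defines $\mathrm{fil}_n\operatorname{Br}L$ by the vanishing of the symbol $\{\alpha,1+t^{n+1}T\}$ over the $t$-adic henselization of $\kappa[[t]][T]$. He shows that its $p$-part is generated by the symbols $[a,b)$, where $a=(a_{s-1},\dots,a_0)$ is a Witt vector with $p^i\operatorname{ord}a_i\ge-n$.

Put $m=\lfloor\delta_C\rfloor$. Some $w\in\Lambda_C$ has $\operatorname{ord}\Trd w=m$, and we may assume that it generates a maximal \'etale subalgebra. By Hensel's lemma $1+t^{2m+1}T$ is the norm of an element $1+t^{m+1}xw$. So $\alpha\in\mathrm{fil}_{2m}$ by the projection formula. As $2m<p$, only the components $a_0$ have poles, and $\alpha_L$ is the class of a logarithmic one-form with a pole of order $<p$. Modulo exact forms and logarithmically regular forms, it is $[a,u)$ with $u\in\kappa\setminus\kappa^p$ and $a$ having a pole of order $0<g<p$. The maximal order of this algebra is generated by the integers of the Artin--Schreier extension and a $p$-th root of $u$. Its normalized discriminant is $(g+1)(1-1/p)$. The base change of $\Lambda_C$ is hereditary, so it contains the radical of a maximal order. This changes the normalized discriminant by at most $2/p$.
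\end{proof}

\begin{lemma}\label{adjunction}
\begin{enumerate}
\item For every curve $C$ we have $(K_X+\delta)\cdot C\ge-(2+C^2)/e_C$.
\item If $f$ is the fibre class of a ruling then $\delta\cdot f\ge2-2/\operatorname{ind}\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $P\subset\Lambda$ be the prime ideal over $C$. Then $\Lambda/P$ is contained in an Azumaya algebra $\tilde\Lambda$ on a smooth curve $\tilde C$ of degree $e_C$ over $C$. The dualizing sheaf of $\Lambda/P$ is a quotient of the fractional ideal $\Lscr=\mathcal Hom(P,\omega_X)$, and it contains $\tilde\Lambda\otimes\omega_{\tilde C}$. Put $E=K_X+\delta+C/e_C$. For divisible $n$ we have $\Lscr^n\subset\Lambda(nE)$, with equality in codimension one. Multiplying local lifts gives a non-zero $\Oscr_{\tilde C}$-linear map $\omega_{\tilde C}^{\otimes n}\to\tilde\Lambda(nE)$ with central image. Hence $-2\le e_CE\cdot C$.

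(2) Take $\Lambda$ in the division algebra, of degree $i$. Its sections over the generic fibre form a field, by Tsen's theorem, and so have dimension $\le i$. Its Euler characteristic there is $i^2(1-\delta\cdot f/2)$.
\end{proof}

\section{Analysis of the centres}\label{seccentre}
By Lemma \ref{ore} we may enlarge $V$ so that it contains elements with leading terms $b$, $\pi b$, $e_{\alpha\beta}b$, $z_1b$, $z_2b$, where $K=k(z_1,z_2)$ and $b$ is a scalar whose degree $E>0$ is the maximal degree in $V$.

Apply Proposition \ref{reduction} to sequences $Y_i$, $\oo_{0,i}$ exhausting $D$ and $k$, and fix a non-principal ultrafilter. We suppress the index $i$ and the bars. The words ``bounded'' and ``tends to'' refer to the ultrafilter. Let $k^*\supset k$ be the ultraproduct of the residue fields. Then $D_{k^*}$ embeds in the ultraproduct of the $Q$: by \eqref{scalar} each non-zero element of $A_{k^*}$ has a multiple with scalar leading term, and so becomes a unit. The same holds after extending the residue fields. We have $p\to\infty$, and the degree $N$ of $Q$ tends to infinity since $A$ is not PI. Also $e_{C_v}=N/r$.

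Products of $e_{C_v}-1$ of the elements $b,z_1b,z_2b$ span a homogeneous piece of $K[\pi^{\pm1};\sigma]$ over $k(C_v)$, because the dimension increases with each factor until this happens. Using also $\pi b$ and $e_{\alpha\beta}b$ we see that $V^{2N}$ contains a $Z$-basis $b_1,\dots,b_{N^2}$ of $Q$.

\subsection{The limit surface}
Let $C$ be a prime divisor of $Z$. Lemma \ref{jsr} gives an operator norm on the completion of $Q$ at $C$ for which $\deg_CV$ is minimal. We normalize so that $Z$ has value group $\ZZ$, and write this minimum as $H_C/N$. Then
\begin{equation}\label{coefficient}
H_C=0\quad\text{or}\quad H_C\ge1.
\end{equation}
If $H_C=0$ we take the norm of a maximal order containing $V$, and at $C_v$ we take the given one. On a model $X$ of $Z$ put $H_X=\sum H_CC$, and let $\Lambda(j)\subset Q$ be the vector bundle defined by $\deg_C\le jH_C/N$ for all $C\subset X$. Thus $V^j\subset H^0(\Lambda(j))$. The $b_l$ and the functionals $\Trd(-\,b_l)$ give injections
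\begin{equation}\label{squeeze}
\Oscr(\lfloor(j/N-2)H_X\rfloor)^{N^2}\to\Lambda(j)\to\Oscr(\lfloor(j/N+2)H_X\rfloor)^{N^2}.
\end{equation}

The trace ring of $\bigoplus V^nt^n$ is finite over an affine central subring and shares a non-zero ideal with $\bigoplus V^nt^n$ \cite[13.9]{MR}. The normalization of this subring is the section ring of an ample $\mathbb Q$-divisor $H'/N$ on a normal model of $Z$. By integrality $H_C$ is the order of $H'$ along $C$. So $H_X$ is nef. Moreover $|V^n|\sim H'^2n^2/2$, whence $H'^2\to\omega$. For general $a,a'\in V$ the norms $\Nrd a$, $\Nrd a'$ are sections of $H'$ which do not vanish on $C_v$ and have non-constant ratio there. Therefore $H'\cdot C_v\ge1$.

The traces $\Trd(V^{6N})$ generate $Z$, since they determine the structure constants of the $b_l$ and the coordinates of $V$. They are sections of $6H'$. So $Z$ is the function field of a projective surface of bounded degree, and these surfaces have a limit over $k^*$. From now on a \emph{model} is a smooth projective model of this limit. It specializes to a model of $Z$ for almost all $i$, which we denote by the same letter. Divisors of bounded degree have limits. On a model dominating the limit, $6H_X$ dominates the hyperplane class. Hence
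\begin{equation}\label{big}
H_X\cdot B\ge1/6
\end{equation}
for every non-zero nef class $B$ which is integral, or effective with coefficients $\ge1$. It also follows that $H_X$ has bounded degree, and by \eqref{squeeze} so has the discriminant $\delta$ of $Q$. The divisor $C_v$ appears on any model on which $\Nrd a/\Nrd a'$ is a morphism.

We now let $H_X$ also denote the limit $\mathbb R$-divisor. Let $\Delta$ be the limit of $\sum\delta_CC$, taken over the curves with $e_C\to\infty$. By Lemma \ref{wild} it is an integral divisor, with coefficient $1$ on tame curves and $\ge2$ on wild ones. Let $\Theta$ be the reduced sum of the other curves which are ramified or lie in $H_X$.

\begin{lemma}\label{mmp}
We have $(K_X+\Delta)\cdot C\ge0$ for $C\subset\Delta$. Every model dominates one on which $K_X+\Delta$ is nef, and $K_X+\Delta$ is the pullback of this nef class plus an effective divisor.
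\end{lemma}
\begin{proof}
Multiply the prime-to-$p$ part of $[Q]$ by the product of the bounded $e_C$. The resulting class has index tending to infinity and discriminant tending to $\Delta$. So Lemma \ref{adjunction} gives the first claim, and $\Delta\cdot f\ge2$ for every ruling. An extremal ray which is negative for $K_X+\Delta$ is then non-negative for $\Delta$, so it is negative for $K_X$ and can be contracted. It does not give a ruling. If $X=\PP^2$, blow up a point, on $\Delta$ if $\Delta\neq0$. By the first claim the exceptional curve has coefficient at most $\max(\operatorname{mult}\Delta-1,0)$, so the lines through the point form a ruling with $\Delta\cdot f<2$. Thus only $(-1)$-curves are contracted.
\end{proof}

\subsection{The Riemann--Roch estimate}
Fix a model $X_0$. On higher models write $H_X=H_{X_0}-\sum m_xE_x$, where $E_x$ is the total transform of the exceptional curve over the (possibly infinitely near) point $x$. Then $\sum m_x^2<\infty$. So the $H_X$ define a class $H$ in the Hilbert space $\mathrm{NS}(X_0)_{\mathbb R}\oplus\ell^2(\{x\})$, whose norm we denote by $\|\ \|$.

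\begin{lemma}\label{estimate}
We have $H^2=\omega$ and $\sum m_x<\infty$. There are base point free divisors $P_\kappa$ on models $X_\kappa$ such that, as $\kappa\to\infty$,
\[
\|P_\kappa-\kappa H\|^2=o(\kappa),\qquad(K_{X_\kappa}+\Delta+\tfrac12\Theta)\cdot P_\kappa\le o(\kappa).
\]
The multiplicity of $P_\kappa$ at $x$ is at most $\kappa m_x$.
\end{lemma}
\begin{proof}
\emph{Step 1.} By Proposition \ref{reduction}(3), for some $l$ the limit of the linear systems $\Trd(V^{\kappa N}b_l)\subset H^0((\kappa+2)H')$ has dimension $\ge\omega\kappa^2/2$. Let $P$ be its moving part, on a model where it is free. By \eqref{big} it is not composed with a pencil when $\kappa$ is large. Clifford's theorem and Riemann--Roch on $P$ give $h^0(P)\le\frac12P^2+2+\frac12\max(-K_X\cdot P,0)$, and $-K_X\cdot P\le-K_{X_0}\cdot P=O(\kappa)$. Hence
\[
P^2\ge\omega\kappa^2-O(\kappa),\qquad P\cdot H\le(\kappa+2)\omega,\qquad H^2\ge\omega.
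\]
By the Hodge index theorem $H^2=\omega$ and $\|P-\kappa H\|^2=O(\kappa)$.

\emph{Step 2.} Let $P$ be any free divisor with $\varphi=\|P-\kappa H\|^2=O(\kappa)$, and put $\Delta'=\Delta+\frac12\Theta$. We claim that for each fixed $n\ge4$ and large $\kappa$
\begin{equation}\label{rr}
(K_X+\Delta')\cdot P\le O(n\varphi+\kappa/\sqrt n),
\end{equation}
with constant independent of $n$. Note first that $P$ has positive multiplicity at $o(\kappa^2)$ points only, so $K_X\cdot P=o(\kappa^2)$ by Cauchy--Schwarz. We work on a model so high that $\|H_X-H\|$ is negligible, and we take $P$ smooth and general.

If $w_\alpha$ are the degrees of an orthogonal basis for the norm at $C$, then
\[
N^{-2}c_1(\Lambda(j))=\frac jNH_X-\sum_C\Bigl(\frac{\delta_C}2+\theta_C(j)\Bigr)C,
\]
where $e_C\theta_C(j)$ is the mean of the fractional parts of the numbers $e_C(jH_C/N-w_\alpha+w_\beta)$. If $e_C$ is bounded and $H_C\ge1$, the average of $\theta_C(j)$ over an interval of length $\sqrt nN$ is $1/2e_C+O(1/\sqrt n)$. So we can choose $j$ (depending on $i$) such that $x=(j/N)H\cdot P$ satisfies
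\[
0\le x-nP^2\le O(\sqrt n\kappa),\qquad N^{-2}c_1(\Lambda(j))\cdot P\le x-\tfrac12\Delta'\cdot P+O(\kappa/\sqrt n).
\]
We have $h^0(\Lambda(j))\le\sum_{l\ge0}h^0(\Lambda(j)(-lP)|_P)$. By \eqref{squeeze} the terms with $l>n$ vanish and the term $l=n$ is $N^2O(\sqrt n\kappa)$. Again by \eqref{squeeze}, $h^1=0$ for $l\le n-2$, and $h^1\le N^2(\max(K_X\cdot P,0)+O(\kappa))$ for $l=n-1$. Adding the Euler characteristics we obtain
\[
N^{-2}h^0(\Lambda(j))\le\frac{x^2}{2P^2}-\frac n2(K_X+\Delta')\cdot P+\max(K_X\cdot P,0)+O(\sqrt n\kappa).
\]
Here $x^2/2P^2=\frac12\omega(j/N)^2+O(n^2\varphi)$. By Proposition \ref{reduction}(3) the left side is at least $\frac12\omega(j/N)^2$ in the limit. This proves \eqref{rr}.

\emph{Step 3.} For the divisors of Step 1, \eqref{rr} shows that the sum of the multiplicities of $P$ is $O(\kappa)$. So $\sum m_x<\infty$ by Fatou's lemma. Let $X_\kappa$ be the blowup of the points with $\kappa m_x\ge1$. On $X_0$ choose a very ample $L_0$ and an integral $L$ such that $L-\kappa H_{X_0}$ is ample and bounded. By the proximity inequalities $M=L-\sum\lfloor\kappa m_x\rfloor E_x$ is nef and big. Put $P_\kappa=K_{X_\kappa}+M+3L_0$. It is relatively nef, hence relatively free, over $X_0$. Its direct image is $0$-regular by Kawamata--Viehweg vanishing. So $P_\kappa$ is free. Finally $\varphi\le O(1)+\sum\min(\kappa m_x,2)^2=o(\kappa)$, and we apply \eqref{rr} with $n$ large.
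\end{proof}

\subsection{Choice of a ruled model}
\begin{proposition}\label{model}
Let $0<\eps<1$. There are a model $X$ with a ruling $f$, a filtered subalgebra $\Ascr=\bigcup\Ascr_j$ of $A_{k^*}$ with the same function field, an effective nef divisor $H$ satisfying \eqref{coefficient}, and bundles $\Lambda(j)$ defined by $H$ as above, such that $\Ascr_j\subset (A_j\otimes k^*)\cap H^0(\Lambda(j))$ and:
\begin{enumerate}
\item All ramified curves and all components of $H$ lie in $\Delta$.
\item A curve $C\not\subset\Delta$ has $H\cdot C\ge1$, or is a $(-2)$-curve disjoint from $\Delta$.
\item $\omega/2\le H^2\le\omega+1$ and $1\le H\cdot f\le3\omega+4$. Moreover $\Delta\cdot f=2$, and $N/e_C\le r$ for the horizontal components $C$ of $\Delta$.
\item Either \textup{(a)} $\Ascr_j=A_j\otimes k^*$ and $H^2\le\omega+\eps$, or \textup{(b)} $|\Ascr_j|\ge H^2j^2/2-o(j^2)$ and there are no $(-2)$-curves.
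\end{enumerate}
\end{proposition}
\begin{proof}
By Lemmas \ref{mmp} and \ref{estimate}, $X_\kappa$ dominates a model on which $K_X+\Delta$ is nef, integral, and of degree $o(1)$ against $H$. By \eqref{big} it is numerically trivial for large $\kappa$. Take this model as $X_0$. On higher models $K_X+\Delta$ is exceptional and pseudo-effective, hence effective.

Suppose $K_X+\Delta\equiv0$ and $x\in X\setminus\Delta$. On models above the blowup of $x$ the class $K+\Delta$ dominates $E_x$. So $m_x=0$ by Lemma \ref{estimate}. If $x\in\Delta$, then by Lemma \ref{mmp} the exceptional curve has coefficient exactly $\operatorname{mult}_x\Delta-1$ in $\Delta$. Thus $K_X+\Delta\equiv0$ persists as long as we only blow up points with $m_x>0$. We consider only such models. Lemma \ref{estimate} also gives $\inf_XH_X\cdot C=0$ for every curve $C$ in $\Theta$.

Call a curve \emph{bad} if it lies in both $\Theta$ and $H_X$. Only finitely many bad curves occur on all these models together. Indeed, a bad exceptional curve over $x$ meets $\Delta$ in one point $y$. Its limit degree is zero, so $m_y=m_x$. If the exceptional curve over $y$ is bad we continue, and this chain ends because $\sum m_x<\infty$. If $x$ lay on no bad curve, the coefficients of $H$ along the chain would be the successive multiples of the first one, and it could not end. So each chain starts on a bad curve $C\subset X_0$, and $C$ is blown up at most $\Delta\cdot C$ times.

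Now take $X$ so high that $\sum_{x\text{ not blown up}}m_x$ is tiny. Then $H_X^2-\omega$ and the degrees of the bad curves are tiny. By \eqref{coefficient} a curve not in $H_X$ has degree $\ge1$ or is disjoint from $H_X$. So the remaining curves of $\Theta$ have degree zero. Contract successively the $(-1)$-curves not in $\Delta$ of degree $<1$. Only the boundedly many bad ones affect $H_X$. So we may assume $H_X^2\le\omega+\eps$, and that the bad curves still have tiny degree. Put $H=H_X$.

A remaining curve $C\not\subset\Delta$ of degree $<1$ has $C^2<0$ by \eqref{big}, and $K_X\cdot C=-\Delta\cdot C\le0$. So it is a $(-2)$-curve disjoint from $\Delta$. The bad part of $H$ is then nef of tiny degree, hence zero by \eqref{big}. What is left of $\Theta$ is a negative definite forest of rational curves, disjoint from the other ramification, with $e_C$ prime to $p$. The cyclic cover attached to a leaf would be branched in at most one point \cite{AM}. Hence $\Theta=0$. This proves (1) and (2).

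The curve $C_v$ lies on $X$, for otherwise its centre would have $m_x\ge1$ and $H^2\ge\omega+1$. So $-K_X\cdot H=\Delta\cdot H\ge1$. The minimal model program with scaling of (a small ample perturbation of) $H$ ends in a $\PP^1$-bundle or in $\PP^2$, with fibres or lines of degree at most $3H^2+1$. If $X\ne\PP^2$ this gives the ruling. If $X=\PP^2$ and $\Delta$ has a point of multiplicity $\ge2$, we blow it up; the exceptional curve lies in $\Delta$. In these cases (4a) holds.

There remains the case where $X=\PP^2$ and $\Delta=C_v$ is a smooth cubic. Then $H=h\Delta$ with $h=rE$, and $9h^2\ge\omega$. A point with $m_x>0$ would have $m_x=h$, by the discussion of bad curves. So $9h^2=\omega$. Near a general point $x\in\Delta$ the completion of $Q$ is split, and $\Lambda(j)$ consists of the maps which shift a periodic chain of free modules $\Nscr_l\subset\Nscr_{l+1}$ by $Ej$ steps. The quotients of the chain have rank $r$ on $\Delta$. Blow up $x$, take $\End(\Nscr_0)$ as the order along the exceptional curve, replace $H$ by its strict transform, and put $\Ascr_j=(A_j\otimes k^*)\cap H^0(\Lambda(j))$. The new condition is that $\Nscr_0\to\Nscr_{Ej}/\Nscr_0$ vanishes at $x$, which amounts to $r^2Ej(Ej+1)/2$ linear equations. So $|\Ascr_j|\ge4h^2j^2-o(j^2)$, while now $H^2=8h^2$. This is (4b). Since $\Ascr_j$ fills more than half of $A_j$, \eqref{folner} shows that the function field is unchanged.

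Finally let $C$ be a horizontal component of $\Delta$. As $\Delta\cdot f=2$, the class $e_C[Q]$ ramifies horizontally along at most one tame section. By Lemma \ref{adjunction}(2) it is trivial. Since period equals index, $e_C\ge e_{C_v}=N/r$.
\end{proof}

\section{Lifting the ruling}\label{secfibre}
Our aim in this section is the following statement in characteristic zero.
\begin{proposition}\label{lift}
There are an algebraically closed field $k'\supset k$, a subfield $K_0=k'(x)$ of a matrix ring over $D_{k'}$, and an order $\Rscr\supset K_0$ in that matrix ring, such that each finite subset of $\Rscr$ lies in a $K_0$-subbimodule $\Xscr$ for which $\Xscr^n$ has left dimension $O(n)$.
\end{proposition}

Use Proposition \ref{model}, with $\eps$ small in terms of $\omega$ and $r$, and put $d=H\cdot f$. Let $\Lambda\supset\Lambda(0)$ be a maximal order. We adjust it along each connected component $\Escr$ of the union of the $(-2)$-curves in (2). Let $\hat X$ be the base change of $X$ to the complete local ring of the rational double point to which $\Escr$ contracts. Its Brauer group is trivial, so there $\Lambda=\mathcal End(\Fscr)$. Replace $\Fscr$ by the full sheaf which agrees with it outside $\Escr$. It is globally generated with reflexive direct image, and $H^1(\Fscr^\vee)=0$ \cite{AV}. This changes $\Lambda$ only along $\Escr$, where it still contains $V$, and now
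\begin{equation}\label{tilting}
H^1(\hat X,\Lambda)=0.
\end{equation}

Extend each residue field to an algebraically closed field of infinite transcendence degree. We write $F$ for these fields and for their ultraproduct. A curve is \emph{constant} if it is defined over the original field. Let $f_\lambda$ be a non-constant fibre. By Tsen's theorem $\Lambda$ is generically split on $f_\lambda$, so there is a $\Lambda$-module $\Mscr$ which is a vector bundle of rank $N$ on $f_\lambda$. Let $\pp$ be the product of the prime ideals over the horizontal components of $\Delta$, and put $\Mscr(n)=\Mscr\pp^{-n}$. By Proposition \ref{model}(3) the quotients $\Mscr(n+1)/\Mscr(n)$ have length $\le2r$. So after shifting we may assume $0<h^0(\Mscr)\le2r$.

Let $M_n$ be the ultraproduct of the $H^0(\Mscr(n))$, and $M=\bigcup M_n$. This is an $\Ascr_F$-module with $|M_n|=O(n)$. Counting poles gives
\begin{equation}\label{upper}
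|\xi\Ascr_j|\le dj+O(1)\qquad(\xi\in M).
\end{equation}
If $\lambda$ is generic over a field $k_1\supset k^*$, then $M$ is torsion free over $\Ascr_{k_1}$, because the reduced norm of a non-zero element does not vanish on $f_\lambda$.

\begin{lemma}\label{hodge}
Let $0\ne\xi\in M$ have annihilator $I\subset\Ascr_F$.
\begin{enumerate}
\item $|\xi\Ascr_j|\ge(d-\frac12)j$ for infinitely many $j$.
\item Along $f_\lambda$, $I$ generates the annihilator of $\xi$ in $\Lambda$. Along any other non-constant curve it generates $\Lambda$.
\item There is $u\neq0$ in $\Ascr_{k_1}$, for a field $k_1$ independent of $(\lambda,\xi)$, which lies in $I\Lambda_B$ for every constant curve $B\not\subset\Delta$ with $H\cdot B\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $n$ independent copies $(\lambda_l,\xi_l,I_l)$. For a curve $B\not\subset\Delta$ with $H\cdot B\geq1$ let $c_B(n)$ be the length of $\Lambda_B/\bigcap_lI_l\Lambda_B$, and put $d_n=\sum c_B(n)H\cdot B$. Only boundedly many curves contribute, since $I\ne0$ and the reduced norm of an element of $\Ascr_m$ is a section of $mH$. We have $d_n\ge nd$.

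Put $W=\Ascr_j\cap\bigcap I_l$, with $j$ good for the filtration of $\Ascr$, and $\mu=|\xi\Ascr_j|$. Ordering the matrix entries gives $r^2$ subquotients $W_\alpha\subset K[\pi^{\pm1};\sigma]$ of $\gr W$. The argument for \eqref{folner} applies to right ideals, so $\partial W_\alpha=O(j)$. As in \eqref{scalar},
\[
|W_\alpha|\le|\Ascr_j|/r^2+O(j),\qquad\textstyle\sum|W_\alpha|\ge|\Ascr_j|-n\mu.
\]
Now fix the index $i$, put $U_\nu=H^0(\Lambda(\nu))$ and let $\nu\to\infty$. Over $\bar\FF_p$ the nef and big divisor $H$ is semi-ample, so higher cohomology stays bounded. Riemann--Roch gives $|U_\nu|\sim H^2\nu^2/2$ and $|WU_\nu|\le|U_{\nu+j}|-d_n\nu+O(1)$. The spaces $U_\nu$ are stable under $\Ascr$ on both sides up to a shift, so \eqref{scalar} holds for them. By averaging, there are infinitely many $\nu$ with $|U_{\nu+j}|-r^2|\scl U_\nu|\le(H^2j+c)\nu$, where $c$ is independent of $i$ and $j$. On the other hand $|WU_\nu|\ge\sum_\alpha|W_\alpha\scl U_\nu|$. By Lemma \ref{bm}
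\[
H^2j-d_n+c\ge\frac{(2H^2)^{1/2}}r\sum_\alpha(|W_\alpha|-O(j))^{1/2}.
\]
Take $n=\lfloor\sqrt\eps j\rfloor$. Use $\sqrt{1-y}\ge1-y/2-y^2/2$, together with \eqref{upper} and $|\Ascr_j|\ge(H^2-\eps)j^2/2-o(j^2)$. For large $j$ we get
\[
d_n/n\le\mu/j+O(\sqrt\eps)\le\mu/j+\tfrac12.
\]
This proves (1), and by \eqref{upper} it gives $d_n<n(d+1)$. If (2) failed, each copy would contribute at least $d+1$ to $d_n$. Similarly $c_B(n)<n$ for constant $B$. So the intersections $\bigcap_lI_l\Lambda_B$ stabilize after fewer than $n$ steps, and then they lie in $I\Lambda_B$ for any further independent copy. Take $0\ne u\in\bigcap_{l\le n}I_l$.
\end{proof}

Fix $\xi$, $I$, $u$ and $k_1\subset F$ as above, with $k_1$ algebraically closed, leaving infinitely many independent elements of $F$ unused. Choose a finite set $I_0\subset I$ which generates $I\Lambda_B$ for all curves $B\not\subset\Delta$.

\begin{lemma}\label{acts}
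Let $y_0\in D_F$ satisfy $y_0I_0\subset\Ascr_F$. The $F$-space $\Ascr_Fy_0u$ has a subspace of finite codimension whose elements $y=ba^{-1}$ have the following property: if $M'$ is an independent copy of $M$, then $M'_nb\subset M'_{n+c}a$ for some $c$ and all $n$.
\end{lemma}
\begin{proof}
Let $\Kscr\subset\Lambda$ be the annihilator of $\xi'=\xi u$. By Lemma \ref{hodge} every $y\in\Ascr_Fy_0u$ satisfies $y\Kscr\subset\Lambda$ away from $\Delta$ and the configurations $\Escr$. In other words it is a section of the trace dual $\Kscr^\vee$ there. Along the horizontal components of $\Delta$ it lies in $\pp^{-c}$ for a bounded $c$, since $N/e_C$ and the orders of $\Nrd a$ are bounded. So it suffices to show that, in finite codimension, $y$ has no poles along the $\Escr$ which meet the fibres. Then $y$ maps $\Mscr'(n)$ to $\Mscr'(n+c)$. We may assume that we are in case (4a).

The obstruction lies in $H^1_\Escr(\Kscr^\vee)$. By local duality this is dual to $H^1(\hat X,\Kscr)$, as $\omega_{\hat X}$ is trivial. By \eqref{tilting} the latter embeds in the cokernel of $\xi':H^0(\hat X,\Lambda)\to H^0(\hat X,\Mscr)$. We must bound the dimension of this cokernel.

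We may assume $\xi'\in H^0(\Mscr)$. The length of $\Mscr V^j/\Mscr$ is at most $dj+O(1)$. By Lemma \ref{hodge}(1), applied to $\xi'$, the image of $\xi'V^j$ in it has codimension $<j$ for some $j$ independent of $i$. So for some $n<j$ the space $\Mscr V^{n+1}/\Mscr$ is contained in the sum of $\Mscr V^n/\Mscr$ and this image. Multiplying repeatedly by $V$, we find for almost every $i$
\[
H^0\Bigl(\bigcup_l\Mscr V^l\Bigr)=H^0(\Mscr V^n)+\bigcup_l\xi'V^l.
\]
Since $V^{2N}$ spans $Q$, the left side contains the sections of $\Mscr$ with arbitrary poles on $H$. It is therefore dense in $H^0(\hat X,\Mscr)$. So the cokernel has dimension at most $h^0(\Mscr V^n)$, which is bounded.
\end{proof}

From here on we only use the limit objects, so we are back in characteristic zero.

\begin{lemma}\label{oneparameter}
There is an algebraically closed field $k_1\subset k'\subset F$ such that $F/k'$ has transcendence degree one and $I\cap\Ascr_{k'}=0$.
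\end{lemma}
\begin{proof}
The ideal $I$ is defined over the algebraic closure $F_0$ of a purely transcendental extension $k_1(z_1,z_2,\dots)$. Choose $x,\beta_1,\beta_2,\ldots\in F$ independent over $F_0$. Extend $x$, the $\beta_j$ and the $z_j-\beta_jx$ to a transcendence basis of $F/k_1$, and let $k'$ be the algebraic closure of the field generated by all its members except $x$. Take copies $(F_l,\xi_l)$, $l\ge1$, of $(F,\xi)$ which are independent over $k'$, and extend scalars to their compositum. The corresponding copies of $F_0$ are pairwise independent over $k_1$.

Suppose $0\ne a\in I\cap\Ascr_{k'}$. Then $a$ kills every $\xi_l$. Non-zero submodules of $\xi_l\Ascr$ are faithful over $\Ascr_{k_1}$, so they have at least linear growth, with a uniform constant. By \eqref{curve}, for some $q$ the annihilator of $(\xi_1,\dots,\xi_{q-1})$ kills $\xi_q$. So for some $l<q$ a non-zero submodule of $\xi_q\Ascr$ is a subquotient of $\xi_l\Ascr$. Every vector of $\xi_l\Ascr$ is killed by a non-zero element defined over the $l$-th copy of $F_0$. But such an element acts injectively on $\xi_q\Ascr$, by independence and torsion freeness over $\Ascr_{k_1}$.
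\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Put $\Ascr'=\Ascr_{k'}$ and $D'=D_{k'}$. Let $\bar M$ be the image of $M$ in $M\otimes_{\Ascr'}D'$. The image of $\xi$ is non-zero. By Lemma \ref{length} its annihilator in $D'\otimes F$ is defined over a function field $K'\subset F$ in one variable over $k'$. We may assume that $I_0$ is defined over $K'$ too. The ring $D'\otimes K'$ is hereditary, being a finite separable extension of the principal ideal domain $D'\otimes k'(\mu)$, where $\mu\in K'\setminus k'$. The set $I_0$ generates a proper non-zero right ideal in it. So there is $y_0\in D_{K'}$ outside $D'\otimes K'$ with $y_0I_0\subset D'\otimes K'$. Clearing denominators on the left we get $y_0I_0\subset\Ascr_F$.

The image of $\Ascr_Fy_0u$ in $D_F/(D'\otimes F)$ is a faithful left $\Ascr'$-module, so it is infinite dimensional over $F$. Hence we may choose $y=ba^{-1}$ in Lemma \ref{acts} outside $D'\otimes F$. Enlarge $K'$ so that $y\in D_{K'}$. The inclusion $\bar M_nb\subset\bar M_{n+c}a$ holds when the copies of $F$ acting on $\bar M$ and containing the coefficients of $a,b$ are independent over $k_1$. It is an upper bound on a rank. It remains true when we specialize to copies independent over $k'$, because $a$ remains injective: $\bar M$ is torsion free over $\Ascr'$.

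Write $y$ in a basis of $K'/k'(\mu)$, and replace it by a component $y\in D'(\mu)$ outside $D'\otimes k'(\mu)$. Expand $y=\sum y_j\mu^{-j}$ with $y_j\in D'$. Our inclusion says that
\[
\bar M_ny_j\subset\bar M_{n+c}\quad\text{for all }j,n.
\]
The same holds for $M'_n=\bar M_n\cap K'\xi D'$, which has dimension $O(n)$ over $K'$ by the choice of $K'$.

The $y_j$ satisfy a linear recurrence. So $y_{j+1}=\mathbf cx^j\mathbf b$ for $j\ge0$, with $x\in M_\rho(D')$, a row $\mathbf c$ and a column $\mathbf b$. Multiply $y$ by a non-zero element of $k'[\mu]$, and choose these data, so that $\rho$ is minimal. Then $\rho>0$ and $k'(x)\subset M_\rho(D')$. Also the square matrices $U$ with columns $x^j\mathbf b$ and $U'$ with rows $\mathbf cx^j$ ($0\le j<\rho$) are invertible. Let $\Rscr$ be generated by $K_0=k'(x)$ and $\mathbf b\Ascr'\mathbf c$. It contains $UM_\rho(\Ascr')U'$, so it is an order.

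Let $Z_n$ be the span of the rows $M'_n\mathbf c\,k'[x]$. Multiplication by $U$ embeds it in $(M'_{n+c})^\rho$. So it has dimension $O(n)$ over $K'$ and is stable under $K_0$. For $\Xscr=K_0+K_0\mathbf b\Ascr'_m\mathbf cK_0$ we have $Z_n\Xscr\subset Z_{n+c'}$. If $\xi\in M'_{n_0}$ then, as $U'$ is invertible, $\Xscr^n$ embeds in $\Hom_{K'}(Z_{n_0},Z_{n_0+c'n})$. This has left dimension $O(n)$ over $K_0$.
\end{proof}

\section{Identifying the function field}\label{secfields}
We now finish the proof of Theorem \ref{main}. Keep the notation $D'=D_{k'}$, and regard $S=D'^\rho$ as a $K_0$-$D'$-bimodule, so that $\Rscr\subset\End(S_{D'})$.

\begin{lemma}
If $K_0$ is allowed to be any function field in one variable, we may assume that $S$ is a simple bimodule with endomorphism ring $K_0$.
\end{lemma}
\begin{proof}
Let $S_1\subset S$ be a simple subbimodule. The elements of $\Rscr$ with image in $S_1$, together with $K_0$, restrict to an order in $\End(S_1)$ by Faith--Utumi. The growth condition is inherited. So assume that $S$ is simple, with endomorphism ring $K_1$.

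For a very large algebraically closed field $F\supset K_0$ the module $F\otimes_{K_0}S$ has finite length by Lemma \ref{length}. Its simple factors have only scalar endomorphisms, for reasons of cardinality. So $K_1$ is finite over $K_0$, and it is commutative by Tsen's theorem. The right ideal $J=\{w\in\Rscr\mid K_1w\subset\Rscr\}$ is essential. If $\Xscr=K_1\Xscr\subset J$ is a finite $K_0$-bimodule, then $(K_1+\Xscr K_1)^n\subset\sum_{j\le n}\Xscr^jK_1$. So we may replace $(K_0,\Rscr)$ by $(K_1,K_1+JK_1)$.
\end{proof}

Choose $\Xscr\ni1$ which generates $\End(S_{D'})$ under ring operations and inversion. Let $\bar K$ be an algebraic closure of $K_0$, put $U=\operatorname{Gal}(\bar K/K_0)$, and let $\bar S=\bar K\otimes_{K_0}S$. This is a simple bimodule. Define $\supp\Xscr$ as the set of $g\in\Aut(\bar K/k')$ for which some $0\ne w\in\bar K\otimes_{K_0}\Xscr$ satisfies $wf=g(f)w$ for all $f\in K_0$. Such a $w$ defines a $g$-semilinear automorphism of $\bar S$. Composing these we see that $\Sigma=\supp\Xscr$ satisfies $\Sigma^n\subset\supp\Xscr^n$. So $\Sigma^n$ consists of $O(n)$ cosets $gU$.

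\begin{lemma}
The group $\Pi$ generated by $\Sigma$ has a compact open normal subgroup $U_1$ such that $\Gamma=\Pi/U_1$ is trivial, infinite cyclic or infinite dihedral.
\end{lemma}
\begin{proof}
The group $\Pi$ is locally compact with compact open subgroup $U$. Assume that it is not compact. For $g\in\Pi$ the isomorphism of $\bar S$ with its twist by $g$ is defined over a finite extension $L$ of $K_0\cdot gK_0$. Comparing dimensions over $D'$ gives $[L:K_0]=[L:gK_0]$. So $\Pi$ is unimodular.

We argue as in \cite{CS}, writing $|\ |$ for Haar measure with $|U|=1$. Each interval $[J,2J]$ contains an $n$ with $|\Sigma^{n+1}|-|\Sigma^n|\le c$, and $|\Sigma^n|\ge n$. If $g$ is a word of length $\le n/2c$ in $\Sigma^{\pm1}$, then $|g\Sigma^n\cap\Sigma^n|\ge|\Sigma^n|/2$. The integral of the left side over $\Pi$ is $|\Sigma^n|^2$. So these words form a set of measure at most $2|\Sigma^n|=O(n)$. By the theorem of Trofimov and Losert \cite{Losert,Trofimov}, a compactly generated totally disconnected group of polynomial growth has a compact open normal subgroup. The quotient has linear growth, so it is virtually cyclic. Divide it by its largest finite normal subgroup.
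\end{proof}

The group $\Gamma$ acts faithfully on the function field $K=\bar K^{U_1}$. By Tsen's theorem $\bar S$ descends to a $K$-$D'$-bimodule $S'$. So $K$ is its own centralizer in $Q'=\End(S'_{D'})$, which is a matrix ring over $D'$. Each $\gamma\in\Gamma$ is induced by a unit of $Q'$. Again by Tsen's theorem we may normalize these units to obtain the skew group ring $K\rtimes\Gamma\subset Q'$.

For a finite extension $L$ of $K_0K$, the endomorphism ring of the $D'$-module $L\otimes_{K_0}S=L\otimes_KS'$ is a matrix ring over both $\End(S_{D'})$ and $Q'$. Take the entries over $Q'$ of the matrices over $\Xscr$. They generate $Q'$ under ring operations and inversion, and they lie in finite $K$-bimodules with support in $\Pi$. Such a bimodule is the sum of its generalized eigenspaces, which are indexed by $\Gamma$. So $Q'$ is generated by $\Gamma$ and the ring $\Dscr$ of elements on which the commutators with $K$ act nilpotently. If $\Dscr\ne K$ then it contains an element $\partial$ inducing a non-zero derivation of $K$. Since the characteristic is zero, induction on the order gives $\Dscr=K[\partial]$.

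As $D'$ is not PI, the ring $\Dscr\rtimes\Gamma$ is bigger than $K$. It is simple and noetherian. Its regular elements are units in $Q'$: the torsion part of $Q'$ as a right module is a principal left ideal, so it has non-zero annihilator and vanishes. Hence $Q'=\Frac(\Dscr\rtimes\Gamma)$.

It cannot happen that $\Dscr=K[\partial]$ and $\Gamma$ contains an element $t$ of infinite order. For let $W$ be a finite dimensional subspace of the division ring $K(\partial)(t)$, and let $x\in K\setminus k'$. Clear denominators on the right, and let $W_{lj}\subset K$ be the space of coefficients $f$ of lexicographically leading terms $t^l\partial^jf$. The Loomis--Whitney inequality for $\{(l,j,y)\mid0\le y<|W_{lj}|\}$ gives
\[
|W|\le(|W+xW+\partial W+tW|-|W|)^{3/2}.
\]
By means of a flag this extends to subspaces of the left $K(\partial)(t)$-vector space $Q'$. But by \eqref{folner} it fails for the matrices over $A_n$, when $n$ is good and large.

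Three cases remain: $D'\cong K(t;\delta)$; $D'\cong K(t;\sigma)$; or $\Gamma$ is dihedral and $Q'\cong M_2(K(t;\sigma)^\iota)$, so that $D'\cong K(t;\sigma)^\iota$. In the last case $\sigma$ has infinite order, and $\iota$ is an involution of $K$ which inverts $\sigma$, extended by $t\mapsto t^{-1}$.

We return to the original field $k$, which need not be countable. The algebra $A$ is defined over a countable algebraically closed subfield. So one of these three descriptions holds over some algebraically closed extension of $k$. It is given by finitely many elements of the function field (or of the $2\times2$ matrices over it), namely generators of $K$ together with $\partial$ or generators of $\Gamma$, subject to finitely many relations and to rational expressions for a basis of $V$. Among the generators of $K$ we include a non-constant $x$ which lies in the function field itself; in the dihedral case take $x\in K^\iota$. Specialize these data at a general $k$-point of a finitely generated ring of definition. Then $x$ remains non-constant, and we obtain a homomorphism from $K[\partial]$ or $K\rtimes\Gamma$, now defined over $k$, whose image generates $D$ or $M_2(D)$. Since $D$ is not PI, $\sigma$ still has infinite order. So the source is simple, and the same description holds over $k$.

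Finally consider the dihedral case. If $K$ has genus one, we are in case (3) of the theorem after choosing an origin. Otherwise $K=k(u)$, and we may assume that $(\sigma u,\iota u)$ is $(qu,u^{-1})$ or $(u+1,-u)$. In the first case the ring of invariants is again $k(u)(t;\sigma)$, by \cite[\S13.6]{SV}. In the second, $K(t;\sigma)$ is the skew field of differential operators on $k(t)$, with $u=-t\,d/dt$, and the invariants form the skew field of differential operators on $k(t+t^{-1})$. Both belong to case (2). This proves Theorem \ref{main}.\qed

\begin{thebibliography}{99}
\bibitem{Artin} M. Artin, \emph{Some problems on three-dimensional graded domains}, London Math. Soc. Lecture Note Ser. 238 (1997), 1--19.
\bibitem{AM} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972).
\bibitem{AS} M. Artin and J. T. Stafford, \emph{Noncommutative graded domains with quadratic growth}, Invent. Math. 122 (1995).
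\bibitem{ATV} M. Artin, J. Tate and M. Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem{AV} M. Artin and J.-L. Verdier, \emph{Reflexive modules over rational double points}, Math. Ann. 270 (1985).
\bibitem{Bell} J. Bell, \emph{Filtered deformations of commutative algebras of Krull dimension two}, arXiv:2312.05149.
\bibitem{BIR} J. Bell, C. Ingalls and R. Ramkumar, \emph{Embeddings of quotient division algebras of rings of differential operators}, arXiv:1411.3574.
\bibitem{BK} A. Belov-Kanel and M. Kontsevich, \emph{Automorphisms of the Weyl algebra}, Lett. Math. Phys. 74 (2005).
\bibitem{CI} D. Chan and C. Ingalls, \emph{The minimal model program for orders over surfaces}, Invent. Math. 161 (2005).
\bibitem{CS} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993).
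\bibitem{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).
\bibitem{IS} R. Irving and L. Small, \emph{The Goldie conditions for algebras of bounded growth}, Bull. London Math. Soc. 15 (1983).
\bibitem{Kato} K. Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. 83 (1989).
\bibitem{KL} G. Krause and T. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, Amer. Math. Soc., 2000.
\bibitem{LM} R. Lazarsfeld and M. Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{Lieblich} M. Lieblich, \emph{Twisted sheaves and the period-index problem}, Compos. Math. 144 (2008).
\bibitem{Losert} V. Losert, \emph{On the structure of groups with polynomial growth}, Math. Z. 195 (1987).
\bibitem{MR} J. C. McConnell and J. C. Robson, \emph{Noncommutative noetherian rings}, Wiley, 1987.
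\bibitem{PV} D. Presotto and M. Van den Bergh, \emph{Noncommutative versions of some classical birational transformations}, arXiv:1410.5207.
\bibitem{Rains} E. Rains, \emph{The birational geometry of noncommutative surfaces}, arXiv:1907.11301.
\bibitem{RSS} D. Rogalski, S. J. Sierra and J. T. Stafford, \emph{Ring-theoretic blowing down II: birational transformations}, arXiv:2107.01991.
\bibitem{RS} D. Rogalski and J. T. Stafford, \emph{A class of noncommutative projective surfaces}, Proc. London Math. Soc. 99 (2009).
\bibitem{Sierra} S. J. Sierra, \emph{Classifying birationally commutative projective surfaces}, Proc. London Math. Soc. 103 (2011).
\bibitem{SV} J. T. Stafford and M. Van den Bergh, \emph{Noncommutative curves and noncommutative surfaces}, Bull. Amer. Math. Soc. 38 (2001).
\bibitem{Trofimov} V. I. Trofimov, \emph{Graphs with polynomial growth}, Math. USSR-Sb. 51 (1985).
\bibitem{VdB} M. Van den Bergh, \emph{A translation principle for the four-dimensional Sklyanin algebras}, J. Algebra 184 (1996).
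\end{thebibliography}
\end{document}
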